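\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title{Sublattices of small rank and Siegel theta series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{Number theory}

\begin{abstract}
We prove that a positive definite integral lattice of rank $n$ and bounded level is determined by its Siegel theta series of degree $o(n)$. We also show that linear independence of the theta series of a genus can require degree $n-1$.
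\end{abstract}
\maketitle

\section{Introduction}

An old problem in the theory of quadratic forms is to recover a positive definite lattice from its representation numbers. For a lattice $L$ of rank $n$ and a symmetric $k\times k$ matrix $T$, let
\begin{equation}
r(L,T)=\#\{(x_1,\dots,x_k)\in L^k:(x_i\cdot x_l)=T\}.
\end{equation}
These numbers count the sublattices of rank at most $k$ in each isometry class. They are the Fourier coefficients of the \emph{Siegel theta series} of degree $k$,
\begin{equation}
\theta^{(k)}_L(\tau)=\sum_T r(L,T)e^{\pi i\operatorname{tr}(T\tau)}.
\end{equation}
The series of degree $n$ determines $L$, and the problem is to decide how far the degree can be lowered. Schiemann proved that degree one suffices in rank three but not in rank four \cite{Sch90,Sch97}. Witt \cite{Witt} conjectured, and Igusa \cite{Igusa} and Kneser \cite{Kneser} proved, that the two even unimodular lattices of rank $16$ are first distinguished in degree four. The theta series of the Niemeier lattices become linearly independent in degree $12$, see \cite{BFW}.

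In arbitrary rank, the upper bounds known to us all come from linear independence.
\begin{itemize}
\item Kitaoka \cite{Ki} proved that the theta series of the classes in a genus are linearly independent in degree $n-1$.
\item Andrianov and Yoshida conjectured that degree $n/2$ is enough. See \cite{BS,SP98} for this question and its relation to the theta correspondence.
\item For even unimodular lattices of rank $n\geq 24$, M\"uller \cite{Mu} recently used the endoscopic classification to show that the least degree of linear independence lies between $n/2$ and $3n/4$.
\end{itemize}
By the last result, linear independence of a whole genus cannot give a bound below $n/2$, even in level one.

In this paper we show that a sublinear degree determines the lattice. Let $\LL(n,m)$ be the class of positive definite integral lattices $L$ of rank $n$ with $mL^*\subset L$. It contains the even lattices of level $m$ and the lattices of determinant $m$. Our main result, Theorem \ref{thm:main}, implies that non-isometric members of $\LL(n,m)$ have different theta series of degree $k$ as soon as
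\begin{equation}\label{eq:k}
k\geq Cn\,\frac{(\log(m\log n))^{2/3}}{(\log n)^{1/3}},
\end{equation}
where $C$ is an absolute constant. The right side is $o(n)$ whenever $\log m=o(\sqrt{\log n})$. The bound is asymptotic, and gives nothing new in small rank. We also obtain the following.
\begin{itemize}
\item In the range \eqref{eq:k}, any set of at most $\exp(k^3/(Cn))$ classes in $\LL(n,m)$ has linearly independent theta series (Theorem \ref{thm:main}).
\item For unimodular lattices it is enough to know which of the numbers $r(L,T)$ are nonzero (Corollary \ref{cor:unimod}).
\item In every rank $n\geq3$ there is a genus whose theta series of degree $n-2$ are linearly dependent (Theorem \ref{thm:sharp}). So Kitaoka's bound for linear independence is sharp. Without a restriction on the level, the conjecture of Andrianov and Yoshida fails in every rank $n\geq4$.
\end{itemize}

Like Kitaoka, we look for a sublattice which occurs in only one of the lattices under consideration. We start with $o(n)$ random vectors of length about $\sqrt n$, and show that every tuple with the same Gram matrix gives rise to an isometry between sublattices of almost full rank. This step combines the reverse Minkowski theorem of Regev and Stephens-Davidowitz \cite{RS} with the container idea of Kleitman and Winston \cite{KW}. We then take a tuple for which this partial isometry has the largest defect, and adjoin $o(n)$ vectors which account for the whole defect.

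The paper is arranged as follows. Section \ref{sec:dense} collects what we need from the geometry of numbers. Section \ref{sec:rep} proves an upper bound for representation numbers, which we use in Section \ref{sec:random} to describe the representations of a random Gram matrix. The distinguishing sublattice is constructed in Section \ref{sec:char}, and the main theorem is deduced in Section \ref{sec:theta}. Section \ref{sec:rel}, which can be read on its own, gives the relations in degree $n-2$. Some open problems are collected in Section \ref{sec:further}.

\section{Dense and sparse lattices}\label{sec:dense}

In this section we fix notation and recall the reverse Minkowski theorem. In Sections \ref{sec:dense}--\ref{sec:char} we use parameters
\begin{equation}\label{eq:par}
t=10m(\log 2n+2),\qquad \Big(\frac{(\log t)^2}{\log n}\Big)^{1/3}\leq\eps\leq\eps_0,\qquad g=\lceil n^\eps\rceil,
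\end{equation}
where $\eps_0$ is a sufficiently small absolute constant. These conditions force $n$ to be large and give $t^{100}\leq g\leq n^{1/100}$. All implied constants are absolute and independent of $\eps_0$.

\subsection{Degrees}
A lattice $\Gamma$ always carries a positive definite inner product, and $v(\Gamma)$ is its covolume, with $v(0)=1$. We write $V\ominus W$ for the orthogonal complement of $W$ in $V$. For a sublattice $\Gamma'$, the \emph{quotient} $\Gamma/\Gamma'$ is the orthogonal projection of $\Gamma$ to $\Gamma_\R\ominus\Gamma'_\R$. Spans are taken over $\Q$. For $\lambda>0$ put
\[\deg_\lambda\Gamma=\rk\Gamma\cdot\log\lambda-\log v(\Gamma).\]
If $A,B$ are sublattices of a lattice, the natural bijection $A/(A\cap B)\to(A+B)/B$ does not increase lengths. This gives
\begin{equation}\label{eq:mod}
\deg_\lambda A+\deg_\lambda B\leq\deg_\lambda(A\cap B)+\deg_\lambda(A+B),
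\end{equation}
with equality exactly when $A_\R\ominus(A\cap B)_\R$ is orthogonal to $B$.

Call $\Gamma$ \emph{$\lambda$-dense} if all its quotients have $\deg_\lambda\geq0$, and \emph{$\lambda$-sparse} if all its nonzero sublattices have $\deg_\lambda<0$. By \eqref{eq:mod} there is a largest sublattice $\Gamma_\lambda$ on which $\deg_\lambda$ is maximal. It is primitive and $\lambda$-dense, and $\Gamma/\Gamma_\lambda$ is $\lambda$-sparse. These sublattices form the canonical filtration of Stuhler and Grayson \cite{St,Gr}.

A \emph{contraction} is a homomorphism of lattices which does not increase lengths. A bijective contraction does not increase the covolume. Hence the image of a $\lambda$-dense lattice under a contraction is $\lambda$-dense, and a lattice with an injective contraction to a $\lambda$-sparse lattice is $\lambda$-sparse. In particular, every contraction from a $\lambda$-dense lattice to a $\lambda$-sparse lattice is zero.

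\subsection{Gaussian mass}
Put $\rho_s(A)=\sum_{u\in A}e^{-\pi|u|^2/s^2}$. For $\Gamma$ of rank $d$, $c\in\Gamma_\R$ and $a\geq1$, Poisson summation gives the standard inequalities (cf.\ \cite{Ba})
\begin{equation}\label{eq:gauss}
\rho_s(\Gamma+c)\leq\rho_s(\Gamma),\qquad \rho_{as}(\Gamma)\leq a^d\rho_s(\Gamma),\qquad \rho_s(\Gamma)\geq s^d/v(\Gamma).
\end{equation}
The first remains true for $c$ in a larger Euclidean space, and implies $\rho_s(\Gamma)\leq\rho_s(\Gamma')\rho_s(\Gamma/\Gamma')$ for primitive $\Gamma'$. We also have
\begin{equation}\label{eq:tail}
\rho_s\big(\{u\in\Gamma+c:|u|>s\sqrt d\}\big)\leq e^{-3\pi d/4}\rho_{2s}(\Gamma)\leq5^{-d}\rho_s(\Gamma).
\end{equation}
The reverse Minkowski theorem \cite[Thm. 1.2]{RS} states that if all sublattices of $\Gamma$ have covolume at least $1$, then $\rho_{1/s}(\Gamma)\leq3/2$ for $s=10(\log d+2)$.

\begin{lem}\label{lem:RM}
Let $\Gamma$ have rank $d\leq2n$.
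\begin{enumerate}
\item If $v(\Gamma')\geq\lambda^{\rk\Gamma'}$ for all sublattices $\Gamma'$, then $\rho_{\lambda/t}(\Gamma)\leq3/2$, and $\Gamma$ has at most $2\exp(\pi t^2R^2/\lambda^2)$ vectors of length at most $R$.
\item If $\Gamma$ is $\lambda$-dense, then $\rho_{t\lambda}(\Gamma)\leq\frac32(t\lambda)^d/v(\Gamma)$. Its covering radius is at most $t\lambda\sqrt d$, and it is spanned by lattice vectors of length at most $2t\lambda\sqrt d$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) is the theorem just quoted, rescaled. In (2), part (1) gives $\rho_{1/(t\lambda)}(\Gamma^*)\leq3/2$. By Poisson summation, $\rho_{t\lambda}(\Gamma+c)v(\Gamma)(t\lambda)^{-d}$ lies between $1/2$ and $3/2$ for every $c\in\Gamma_\R$. The bound for the covering radius now follows from \eqref{eq:tail}. The successive minima of a lattice are at most twice its covering radius.
\end{proof}

\subsection{The defect of a sublattice}
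Let $L\in\LL(n,m)$. Sublattices of the integral lattices $L$ and $\sqrt m\,L^*$ have covolume at least $1$. By duality, $L$ and $L^*$ are $\sqrt m$-dense. If $\Lambda$ is $L$ or $L^*$, define the \emph{defect} of a sublattice $\Gamma\subset\Lambda$ by
\[h(\Gamma,\Lambda)=\deg_t\Lambda-\deg_t\Gamma.\]

\begin{lem}\label{lem:h}
Let $h=h(\Gamma,\Lambda)$. Then $h\geq0$, and $\Lambda$ is generated as a group by $\Gamma$ and at most $2h$ further vectors. If $\Lambda=L$ and $\pi$ is the orthogonal projection onto $\Gamma_\R$, then $[\pi L:\Gamma]\leq e^{2h}$.
\end{lem}

\begin{proof}
Let $q=n-\rk\Gamma$. The first assertions follow from
\[h=\deg_t(\Lambda/\Gamma)+\log[\Lambda\cap\Gamma_\R:\Gamma]\geq q\log2+\log[\Lambda\cap\Gamma_\R:\Gamma].\]
For the last, $L^*\cap\ker\pi$ is dual to $L/\Gamma$, so $v(L\cap\ker\pi)\leq m^qv(\Gamma)/v(L)$. Therefore
\[[\pi L:\Gamma]=\frac{v(\Gamma)v(L\cap\ker\pi)}{v(L)}\leq m^q\frac{v(\Gamma)^2}{v(L)^2}\leq e^{2h}.\qedhere\]
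\end{proof}

\section{Isotropic tuples and representation numbers}\label{sec:rep}

In this section we bound the number of tuples with a given Gram matrix. Let $L_0,L\in\LL(n,m)$ and $M=L_0\oplus L$, with projections $\pr_0$ and $\pr$. Besides its Euclidean inner product, $M$ carries the integral form
\[\langle(x,y),(x',y')\rangle=x\cdot x'-y\cdot y'.\]
The symbol $\perp$ and the word \emph{isotropic} (meaning totally isotropic) refer to this form. Lengths, quotients and $\ominus$ refer to the Euclidean structure. On an isotropic subspace, both projections multiply lengths by $1/\sqrt2$.

Tuples $(x_i)\in L_0^j$ and $(y_i)\in L^j$ have the same Gram matrix exactly when the vectors $z_i=(x_i,y_i)$ span an isotropic subspace. For $F\subset\{1,\dots,j\}$ put
\[K(F)=\{z\in M:\langle z,z_i\rangle=0\text{ for }i\in F\}.\]
The next lemma says that a few of the $z_i$ confine all the others to a small set of cosets. It is modelled on \cite{KW}.

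\begin{lem}\label{lem:cont}
Let $1\leq\sigma,R\leq n$. To every sublattice $K\subset M$ one can attach a set $\CC(K)$ of cosets of $K_\sigma\cap K_\sigma^\perp$ with
\[\#\CC(K)\leq\exp(2\sqrt n+\pi t^2R^2/\sigma^2),\]
so that the following holds. If $z_1,\dots,z_j\in M$ have length at most $R$ and span an isotropic subspace, then there is a set $F$ with $\#F\leq10n\log(2\sigma)/\log n$ such that every $z_l$ lies in a coset from $\CC(K(F))$.
\end{lem}

\begin{proof}
Write $H=K_\sigma$. All sublattices of $\sigma H^*$ have covolume at least $1$. Call $\xi\in H^*$ \emph{admissible} if $|\xi|\leq R$ and $\xi$ lies in the span of at most $\log n$ vectors of $\sigma H^*$ of length at most $2tn^{1/5}\sqrt{\log n}$. By Lemma \ref{lem:RM}(1) there are $\exp(O(t^6n^{2/5}))$ such spans. Distinct points of $\sigma H^*$ are at least $1$ apart, so each span contains at most $(2\sigma R+1)^{\log n}$ admissible vectors. In all there are at most $e^{\sqrt n}$ admissible vectors.

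Let $\CC(K)$ consist of the cosets of those $z\in K$ for which $|z|\leq R$ and the functional $\langle z,\cdot\rangle|_H$ is admissible. Such a coset is determined by this functional together with $z+H$. Applying Lemma \ref{lem:RM}(1) to $K/H$ gives the bound for $\#\CC(K)$.

Now let $d(F)$ be the maximum of $\deg_{2\sigma}$ on the sublattices of $K(F)$. As $M$ is integral, $0\leq d(F)\leq2n\log2\sigma$. Choose $F$ to minimize $d(F)+\frac15\#F\log n$. Comparison with the empty set gives the bound for $\#F$.

Put $H=K(F)_\sigma$, fix $l$, and let $H'\subset K(F\cup\{l\})$ attain $d(F\cup\{l\})$. By \eqref{eq:mod}, the quotient $Q=H/(H\cap H')$ satisfies
\[\deg_{2\sigma}Q\leq\deg_{2\sigma}(H+H')-\deg_{2\sigma}H'\leq d(F)-d(F\cup\{l\})\leq\tfrac15\log n.\]
Also $\deg_{2\sigma}Q=\deg_\sigma Q+\rk Q\cdot\log2$ and $\deg_\sigma Q\geq0$. Thus $\rk Q\leq\log n$ and $v(\sigma Q^*)\leq n^{1/5}$. Since $\sigma Q^*\subset\sigma H^*$ has no sublattice of covolume less than $1$, it is $n^{1/5}$-dense. The functional $\langle z_l,\cdot\rangle|_H$ vanishes on $H\cap H'$, so it lies in $Q^*$. By Lemma \ref{lem:RM}(2) it is admissible. Finally, $z_l\in K(F)$ by isotropy.
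\end{proof}

\begin{prop}\label{prop:r}
Let $T$ be the Gram matrix of at most $n$ vectors of $L_0$ of length at most $t^3\sqrt n$. Then
\[r(L,T)\leq\exp\big(O(n^2(\log t)^2/\log n)\big).\]
\end{prop}

\begin{proof}
Let $(x_i)$ be the given vectors. For each representation $(y_i)$ of $T$, apply Lemma \ref{lem:cont} with $R=t^3\sqrt{2n}$ and $\sigma=t^5$. There are at most $2^n$ choices for $F$, and $\#F\ll n\log t/\log n$. For each $y_i$ with $i\in F$ there are at most $e^{\pi n}\rho_{t^3}(L)\leq2e^{\pi n}t^{4n}$ choices. These determine $K(F)$. Each remaining $y_l$ is determined by a coset from $\CC(K(F))$, because $\pr_0$ is injective on an isotropic lattice. There are at most $e^{n/\log n}$ such cosets.
\end{proof}

\section{Copies of a random tuple}\label{sec:random}

Let $\FF\subset\LL(n,m)$ be a nonempty set of at most $\exp(\eps^3n^2)$ lattices, and let $L_0\in\FF$ have the least covolume. From now on
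\[j=\lceil200\eps n\rceil,\qquad R=g^2\sqrt n,\qquad\sigma=g^3,\qquad\lambda=t^3.\]
A vector is \emph{short} if its length is at most $R$.

A \emph{copy} of $X=(x_i)\in L_0^j$ is a pair $(L,Y)$, where $L\in\FF$ and $Y=(y_i)\in L^j$ has the same Gram matrix as $X$. To a copy we attach $M$ and $z_i$ as in Section \ref{sec:rep}, and also
\begin{itemize}
\item the lattice $K=K(\{1,\dots,j\})$,
\item the primitive sublattice $O\subset K$ spanned by the short vectors of $K$,
\item the primitive sublattice $S\subset K$ containing $O$ with $S/O=(K/O)_\lambda$,
\item the isotropic space $P=S_\Q\cap S^\perp$.
\end{itemize}
Thus $S/O$ is $\lambda$-dense and $K/S$ is $\lambda$-sparse. We will show that for a suitable $X$, the space $P$ is always the graph of a partial isometry of almost full rank. For an isotropic lattice $\Gamma\subset M$ write $h(\Gamma)=h(\pr_0\Gamma,L_0)$. By the choice of $L_0$ we have $h(\pr\Gamma,L)\leq h(\Gamma)$.

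\begin{lem}\label{lem:random}
There is an $X\in L_0^j$ with all $|x_i|\leq t^3\sqrt n$ which has the following property. For every copy of $X$ there is a primitive isotropic sublattice $\Gamma\subset O$ such that $\pr_0\Gamma$ is $t^2$-dense, $h(\Gamma)\ll\eps^2n$, and $O+K_\sigma\subset\Gamma^\perp$.
\end{lem}

\begin{proof}
Put $s=t^3$. Choose the $x_i$ independently, with probabilities proportional to $e^{-\pi|x|^2/s^2}$. By \eqref{eq:tail}, they all have length at most $s\sqrt n$ with probability at least $3/4$. We consider only such $X$, so that the $z_i$ are short.

Given a copy, take $F$ from Lemma \ref{lem:cont}. Then $\#F\leq j/4$. Put $H=K(F)_\sigma$ and $H_0=H\cap H^\perp$, and write $\bar z=\langle z,\cdot\rangle|_H$. Select short vectors $w_1,\dots,w_b\in K$ one at a time so that the $\bar w_a$ are linearly independent, using the $z_i$ for as long as possible. Stop when $b=\lfloor j/4\rfloor$ or when no further choice exists. Let $I$ consist of $F$ and the indices of the $z_i$ used, so that $\#I\leq j/2$. Put
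\[\Gamma_1=H_0\cap\{w_1,\dots,w_b\}^\perp.\]

The \emph{record} of the copy consists of $F$, the indices used, $L$, the $y_i$ for $i\in I$, the cosets $w_a+H$, and the cosets $z_l+H_0$ for $l\notin I$. For each of these cosets there are at most $e^{n/\log n}$ possibilities, by Lemmas \ref{lem:RM} and \ref{lem:cont}. So Proposition \ref{prop:r} shows that, for given $I$ and $(x_i)_{i\in I}$, there are $\exp(O(\eps^3n^2))$ possible records.

We claim that $(x_i)_{i\in I}$ and the record determine $\Gamma_1$ and the cosets $z_l+\Gamma_1$ for $l\notin I$. If $w_a$ is one of the $z_i$, let $w_a^0=w_a$. Otherwise let $w_a^0$ be a representative of $w_a+H$ depending only on this coset. Then $\Gamma_1=H_0\cap\{w_1^0,\dots,w_b^0\}^\perp$, and it suffices to determine the numbers $\langle z_l,w_a^0\rangle$. In the first case they vanish. In the second case the $z_i$ were exhausted before $w_a$ was selected, so $\bar z_l=\sum_{i\in I}c_i\bar z_i$. Suitable $c_i$ can be read off from $z_l+H_0$. The vector $z_l-\sum c_iz_i$ pairs to zero with both $H$ and $w_a$, so $\langle z_l,w_a^0\rangle=\sum c_i\langle z_i,w_a^0\rangle$. This proves the claim.

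Put $p=\rho_s(\pr_0\Gamma_1)/\rho_s(L_0)$. By the claim and \eqref{eq:gauss}, a given record occurs with probability at most $p^{j/2}$, conditionally on $(x_i)_{i\in I}$. Summing over $I$ and over the records, we find an $X$ such that every copy satisfies $p\geq\exp(-O(\eps^2n))$.

Define $\Gamma\subset\Gamma_1$ by $\pr_0\Gamma=(\pr_0\Gamma_1)_{t^2}$, and let $q=n-\rk\Gamma$. Apply Lemma \ref{lem:RM} and \eqref{eq:gauss} to the $t^2$-dense lattice $\pr_0\Gamma$ and to the $t^2$-sparse lattice $\pr_0\Gamma_1/\pr_0\Gamma$. This gives
\[p\leq\frac{3s^{n-q}}{2v(\pr_0\Gamma)}\cdot\frac{3t^{2q}}2\cdot\frac{v(L_0)}{s^n}=\frac94e^{-h(\Gamma)}.\]
Hence $h(\Gamma)\ll\eps^2n$, and $q\ll\eps^2n$ by Lemma \ref{lem:h}.

Since $H\subset\Gamma^\perp$, we have $\rk H\leq n+q$. The independent functionals $\bar w_a$ vanish on $\Gamma$, so $b\leq2q<\lfloor j/4\rfloor$. The selection therefore stopped because the $\bar w_a$ span all $\bar w$ with $w\in K$ short. It follows that $O\subset\Gamma^\perp$. As the $z_i$ lie in $O$, we get $\Gamma\subset K$, and then $\Gamma\subset O$ by Lemma \ref{lem:RM}(2). Finally, the $\sigma$-dense lattice $K_\sigma$ maps to zero in $K(F)/H$, so $K_\sigma\subset H\subset\Gamma^\perp$.
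\end{proof}

We fix such an $X$. For every copy, the $z_i$ lie in $O\cap K^\perp\subset P$.

\begin{prop}\label{prop:structure}
Every copy of $X$ has the following properties.
\begin{enumerate}
\item There are short vectors $w_1,\dots,w_a\in K$, with $a\ll\eps^2n$, such that every contraction from $S$ to a $\lambda$-sparse lattice which kills the $w_i$ is zero.
\item $\rk S\leq n+O(\eps n)$.
\item There is a primitive sublattice $N\subset P\cap M$ such that $\pr_0N$ is $t^2$-dense and $h(N)\ll\eps n\log t$. Each of $L_0$ and $L$ is generated by the projection of $N$ and $O(\eps n)$ further vectors.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\Gamma$ be as in Lemma \ref{lem:random}, and let $q=n-\rk\Gamma\ll\eps^2n$. Both $O$ and $K_\sigma$ have rank at most $n+q$. So $O$ is spanned by $\Gamma$ and $a\leq2q$ short vectors $w_i$. A contraction as in (1) kills the $\lambda$-dense lattice $\Gamma$. Hence it kills $O$ and factors through the $\lambda$-dense lattice $S/O$. This proves (1).

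Let $Q$ be the image of $S$ in the $\sigma$-sparse lattice $K/K_\sigma$. As $\Gamma$ maps to zero, the image of $O$ is spanned by at most $a$ vectors of length at most $R$. The quotient of $Q$ by this image is $\lambda$-dense. Thus
\[\sigma^{\rk Q}\leq v(Q)\leq R^a\lambda^{\rk Q}.\]
It follows that $\rk Q\ll a\log n/\log g\ll\eps n$, which gives (2).

For (3), consider the contraction $S\to\Gamma^*$ given by $z\mapsto\langle z,\cdot\rangle|_\Gamma$. It kills $O$, so its image $Q'$ is $\lambda$-dense of rank $O(\eps n)$. The lattice $N'=\Gamma\cap S^\perp$ has corank $\rk Q'$ in $\Gamma$, and $v(N')\leq v(\Gamma)v(Q')$. Hence $h(N')\ll\eps n\log t$. Define $N\subset N'$ by $\pr_0N=(\pr_0N')_{t^2}$. Then
\[0\leq h(N)\leq h(N')-\rk(N'/N)\log t.\]
So $N$ is primitive of corank $O(\eps n)$ in $\Gamma$. The last assertion follows from Lemma \ref{lem:h} applied to the two projections of $\Gamma$.
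\end{proof}

\section{A distinguishing subspace}\label{sec:char}

In this section we find a subspace of small dimension which singles out one class in $\FF$. Write $V=L_\Q$ and $V_0=(L_0)_\Q$.

\begin{defn}
An \emph{embedding} of a subspace $U\subset V$ in a lattice $L'$ is a linear isometric map $\phi:U\to L'_\Q$ with $\phi(U\cap L)\subset L'$ and $\phi(U\cap L^*)\subset L'^*$.
\end{defn}

If $(L,Y)$ is a copy, $L'\in\FF$ and $U$ contains the $y_i$, then $(L',\phi Y)$ is another copy. We mark the objects attached to it with primes. The map $\Phi(x,y)=(x,\phi y)$ on $V_0\oplus U$ preserves both lengths and $\langle\ ,\ \rangle$.

\subsection{Spanning by short vectors}
Embeddings carry short vectors of $K$ to short vectors of $K'$. To exploit this, we express long vectors through short ones.

\begin{lem}\label{lem:short}
Let $\Gamma$ have covering radius at most $R_0$.
\begin{enumerate}
\item If $w\in\Gamma$ and $|w|\leq dR_0$ with $d\geq1$, then $w$ lies in the span of at most $1+\log d/\log g$ vectors of $\Gamma$ of length at most $2gR_0$.
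\item Let $\Gamma'$ contain $\Gamma$ with finite index $\Delta$, and be generated by $\Gamma$ and $c$ further vectors. Then $\Gamma'\subset\Gamma+B$, where the subspace $B$ is spanned by at most $c+\log\Delta/\log g$ vectors of $\Gamma$ of length at most $2gR_0$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $e=1+\lfloor\log d/\log g\rfloor$. Choose $u_i\in\Gamma$ within $R_0$ of $w/g^i$, with $u_0=w$ and $u_e=0$. Then $w=\sum_{i<e}g^i(u_i-gu_{i+1})$, which proves (1). For (2), write the finite quotient group as a sum of at most $c$ cyclic groups, of orders $d_i$. Represent their generators by vectors $f_i$ of length at most $R_0$, and apply (1) to each $d_if_i$.
\end{proof}

\begin{lem}\label{lem:W}
For every copy of $X$ there is a subspace $W\subset S_\Q$ of dimension $O(\eps n)$, containing the $z_i$, with the following properties.
\begin{enumerate}
\item $S_\Q=W+P$.
\item Put $B=W\cap P$, $E=V\ominus\pr P$ and $A=\pr B\oplus E$. Then
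\[L=\pr(P\cap M)+(A\cap L),\qquad L^*=\pr(P\cap M^*)+(A\cap L^*).\]
\item If $\phi$ embeds a subspace containing $\pr W$ in $L'\in\FF$, then $\Phi W\subset S'_\Q$.
\end{enumerate}
\end{lem}

\begin{proof}
Take $N$ and the $w_i$ from Proposition \ref{prop:structure}. Identify $N_\Q$ with its two projections, and for the moment give it the metric they induce. Then $N$ is integral, with covering radius at most $R_0=t^3\sqrt n$. Let $\pi_0:V_0\to N_\Q$ and $\pi:V\to N_\Q$ be the orthogonal projections. The Euclidean projection of $M_\Q$ onto $N_\Q$ is $\varpi(x,y)=\frac12(\pi_0x+\pi y)$.

Put $N^\sharp=\pi_0L_0+\pi L$. By Proposition \ref{prop:structure}(3) and Lemma \ref{lem:h}, this lattice contains $N$ with index $\exp(O(\eps n\log t))$, and it is generated over $N$ by $O(\eps n)$ vectors. Its dual is $N^\vee=N_\Q\cap M^*$, and $mN^\vee\subset N\subset N^\vee$. We claim that there is a subspace $B_1$, spanned by $O(\eps n)$ short vectors of $N$, such that
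\begin{equation}\label{eq:B1}
N^\sharp+\varpi(S)\subset N+B_1,\qquad N^*\subset N^\vee+B_1,\qquad\varpi(w_i)\in B_1.
\end{equation}

It suffices to meet the three conditions separately. We have $2\varpi(S)\subset N^\sharp$, and $S$ is generated over $N$ by $O(\eps n)$ vectors. So Lemma \ref{lem:short}(2) gives the first condition. The finite quotient group of $N^*$ by $N^\vee$ is dual to that of $N^\sharp$ by $N$. So the same lemma applied to $N^\vee$ gives the second, after we multiply the resulting vectors by $m$.

For the third condition, the vectors $2\varpi(w_i)\in N^\sharp$ have length at most $2R$. Their span therefore meets $N$ in a lattice of covolume at most $(2R)^a[N^\sharp:N]$. By Minkowski's second theorem, it is spanned by at most $a$ vectors of $N$ whose lengths have product at most $(2R\sqrt n)^a[N^\sharp:N]$. Each length is at least $1$. Lemma \ref{lem:short}(1) replaces these by
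\[\ll a+\frac{a\log n+\eps n\log t}{\log g}\ll\eps n\]
vectors. In all three cases the vectors obtained have length at most $2\sqrt2\,mgR_0\leq R$ in $M$. This proves the claim.

Let $W_1=B_1\oplus(S_\Q\ominus N_\Q)$, and let $W$ be spanned by $W_1$ and the $z_i$. Then $\dim W\ll\eps n$, and (1) holds because $N\subset P$. Moreover $B$ contains $B_1$ and $P\ominus N_\Q$, so $A$ contains $\pr B_1$ and $V\ominus\pr N_\Q$. Since $\pi L\subset N^\sharp$ and $\pi L^*\subset N^*$, property (2) follows from \eqref{eq:B1}.

For (3), compose $\Phi:S\cap W_1\to K'$ with the projection to the $\lambda$-sparse lattice $K'/S'$. The resulting contraction kills all short vectors. In particular it kills $S\cap B_1$ and the $w_i$, which lie in $W_1$ by \eqref{eq:B1}. Again by \eqref{eq:B1}, we have $S=N+(S\cap W_1)$, and hence
\[(S\cap W_1)/(S\cap B_1)=S/N.\]
The contraction therefore extends to $S$, and it is zero by Proposition \ref{prop:structure}(1). Thus $\Phi W_1\subset S'_\Q$. The vectors $\Phi z_i=z_i'$ also lie in $S'$.
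\end{proof}

\subsection{An extremal copy}
We can now prove the main result of this section.

\begin{prop}\label{prop:char}
There are a lattice $L\in\FF$ and a subspace $U\subset L_\Q$ of dimension $O(\eps n)$ such that every $L'\in\FF$ in which $U$ embeds is isometric to $L$.
\end{prop}

\begin{proof}
The set of copies of $X$ is finite and contains $(L_0,X)$. Among the copies for which the rank of $\langle\ ,\ \rangle$ on $S$ is largest, choose $(L,Y)$ to maximize
\[\eta=h(\pr(P\cap M),L)+h(\pr(P\cap M^*),L^*).\]
Take $W,B,E,A$ from Lemma \ref{lem:W} and put $U=A+\pr W$. Since $N\subset P$, we have $\dim U\ll\eps n$. Let $\phi$ be an embedding of $U$ in $L'\in\FF$.

The form has the same rank on $W$ as on $S$, and $\Phi W\subset S'_\Q$. By maximality it has this rank on $S'$ too. Consequently $S'_\Q=\Phi W+P'$, which gives
\begin{equation}\label{eq:max}
\Phi B\subset P'\qquad\text{and}\qquad\eta'\leq\eta.
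\end{equation}

We next prove the opposite inequality. Let $(\Lambda_0,\Lambda,\Lambda')$ be either $(L_0,L,L')$ or the triple of their duals, and put
\begin{align*}
\Pi&=\pr\big(P\cap(\Lambda_0\oplus\Lambda)\big),&B_\Lambda&=B\cap(\Lambda_0\oplus\Lambda),\\
\Pi'&=\pr\big(P'\cap(\Lambda_0\oplus\Lambda')\big),&J&=\{z\in\Lambda_0\oplus(A\cap\Lambda):\Phi z\in P'\}.
\end{align*}
The lattice $J$ is isotropic, and $B_\Lambda\subset J\subset m^{-1}K$. Suppose that $z\in J\cap S_\Q$. Then $z\perp W$, because $\Phi z\in P'$. Also $z\perp P$, so $z\in P$. As $A\cap\pr P=\pr B$, we get $z\in B$. Thus $J\cap S_\Q=B_\Lambda$, and there is an injective contraction $J/B_\Lambda\to m^{-1}(K/S)$. The target is $(\lambda/m)$-sparse and $\lambda/m\geq\sqrt2\,t$. Therefore
\begin{equation}\label{eq:J}
\deg_t\pr J\leq\deg_t\pr B_\Lambda,\qquad\text{with equality only if }J=B_\Lambda.
\end{equation}

The lattices $A\cap\Lambda$ and $\Pi$ have sum $\Lambda$ and intersection $\pr B_\Lambda$. Equality holds for them in \eqref{eq:mod}, since $E$ is orthogonal to $\Pi$. Hence
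\[h(\Pi,\Lambda)=\deg_t(A\cap\Lambda)-\deg_t\pr B_\Lambda.\]
The lattices $\phi(A\cap\Lambda)$ and $\Pi'$ have intersection $\phi(\pr J)$. So \eqref{eq:mod} and \eqref{eq:J} give
\[h(\Pi',\Lambda')\geq h\big(\Pi'+\phi(A\cap\Lambda),\Lambda'\big)+\deg_t(A\cap\Lambda)-\deg_t\pr J\geq h(\Pi,\Lambda).\]
Add these inequalities for the two triples and compare with \eqref{eq:max}. We see that equality holds at every step. Thus $J=B_\Lambda$, the space $\phi E$ is orthogonal to $\pr P'$, and
\begin{equation}\label{eq:gen}
\Lambda=\Pi+(A\cap\Lambda),\qquad\Lambda'=\Pi'+\phi(A\cap\Lambda)
\end{equation}
for both triples. In particular $V'=\pr P'\oplus\phi E$.

It remains to construct an isometry. Define isometric maps $\iota$ and $\iota'$ from $V$ and $V'$ to the orthogonal sum $V_0\oplus E$ by
\[\iota(\pr z+e)=(\pr_0z,e),\qquad\iota'(\pr z'+\phi e)=(\pr_0z',e),\]
where $z\in P$, $z'\in P'$ and $e\in E$. By \eqref{eq:max} we have $\iota=\iota'\phi$ on $A$. We claim that $\iota L$ and $\iota'L'^*$ have integral inner products. By \eqref{eq:gen} there are three cases to check. The images of the two lattices $\Pi$ and $\Pi'$ involved lie in $L_0$ and $L_0^*$. The lattice $\iota(A\cap L)$ lies in $\iota'L'$, and the lattice $\iota'\phi(A\cap L^*)$ lies in $\iota L^*$. This proves the claim. In the same way, $\iota'L'$ and $\iota L^*$ have integral inner products.

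It follows that $\alpha=\iota'^*\iota$ maps $L$ to $L'$, and that its adjoint $\alpha^*$ maps $L'$ to $L$. So $\alpha^*\alpha$ is a self-adjoint endomorphism of $L$ with eigenvalues in $[0,1]$. The product of its nonzero eigenvalues is an integer, so they all equal $1$. Thus $\alpha^*\alpha$ is an orthogonal projection, and it is the identity on $A$.

Its kernel in $L$ is an orthogonal summand of $L$, and hence is $t$-dense. By Lemma \ref{lem:RM}(2) the kernel is spanned by short vectors $y$. Such a $y$ is orthogonal to $A$, which contains the $y_i$. Therefore $(0,y)\in O\subset P^\perp$, which means that $y\in E\subset A$. So $y=0$. Hence $\alpha^*\alpha=1$, and $\alpha$ is an isometry from $L$ onto $L'$ with inverse $\alpha^*$.
\end{proof}

\section{Theta series of sublinear degree}\label{sec:theta}

In this section we translate Proposition \ref{prop:char} into a statement about theta series.

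\begin{thm}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $n\geq3$ and $m\geq1$, and let $k$ satisfy \eqref{eq:k}. Then any set of at most $\exp(k^3/(Cn))$ pairwise non-isometric lattices in $\LL(n,m)$ has linearly independent theta series of degree $k$. In particular, two lattices in $\LL(n,m)$ with the same theta series of degree $k$ are isometric.
\end{thm}

\begin{proof}
Suppose that $\sum_{L\in\FF}c_L\theta_L^{(k)}=0$, where $\FF$ is a nonempty set as in the statement and all $c_L\neq0$. If $k\geq n$, a member of $\FF$ of least covolume is represented by no other member, and this is a contradiction.

So let $k<n$, and put $\eps=k/(C_1n)$ with $C_1$ a large absolute constant. If $C$ is large in terms of $C_1$, then \eqref{eq:par} holds and $\#\FF\leq\exp(\eps^3n^2)$. Proposition \ref{prop:char} gives $L_1\in\FF$ and a subspace $U\subset(L_1)_\Q$, of dimension $u\leq k/2$, which embeds in no other member of $\FF$. By the Siegel operator, our relation also holds in degree $2u$.

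Define $\Theta_L$ in the same way as $\theta_L^{(2u)}$, but counting tuples in $L^u\times(L^*)^u$. Poisson summation in the last $u$ vectors gives
\[\theta_L^{(2u)}\begin{pmatrix}\tau_1&\zeta\\{}^t\zeta&\tau_2\end{pmatrix}
=v(L)^{-u}\det(\tau_2/i)^{-n/2}\,
\Theta_L\begin{pmatrix}\tau_1-\zeta\tau_2^{-1}\,{}^t\zeta&\zeta\tau_2^{-1}\\\tau_2^{-1}\,{}^t\zeta&-\tau_2^{-1}\end{pmatrix}.\]
The substitution is an automorphism of the Siegel upper half space, so
\[\sum_{L\in\FF}c_Lv(L)^{-u}\Theta_L=0.\]
Let $T$ be the Gram matrix of a basis of $U\cap L_1$ followed by a basis of $U\cap L_1^*$. The coefficient of $\Theta_L$ at $T$ is the number of embeddings of $U$ in $L$. It is positive for $L_1$ and zero for the other members of $\FF$. Hence $c_{L_1}=0$, a contradiction.

The last assertion follows since $\exp(k^3/(Cn))\geq2$ when $C$ is large.
\end{proof}

By M\"uller's lower bound \cite{Mu}, some restriction on the number of lattices is necessary, already for $m=1$.

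\begin{cor}\label{cor:unimod}
Let $n\geq3$ and $k\geq Cn(\log\log n)^{2/3}(\log n)^{-1/3}$. Two unimodular lattices of rank $n$ which represent the same lattices of rank at most $k$ are isometric.
\end{cor}

\begin{proof}
We may assume $k<n$. Apply Proposition \ref{prop:char} to the two lattices, with $\eps$ as in the last proof. For unimodular lattices, an embedding of $U\subset L_\Q$ in $L'$ is the same as a representation of $U\cap L$ by $L'$.
\end{proof}

\section{Relations in degree $n-2$}\label{sec:rel}

In this section we show that Kitaoka's theorem on linear independence cannot be improved. The underlying principle goes back to Rallis \cite{Ra}: the determinant character of an orthogonal group in $n$ variables does not occur in the theta correspondence in degree less than $n$. The disconnectedness of the orthogonal group has also been exploited by Schulze-Pillot \cite{SP99} to construct Siegel modular forms with equal $L$-functions. The argument below needs no representation theory.

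\begin{lem}\label{lem:pointed}
For each $n\geq3$ there are an integral lattice $L$ of rank $n$ and a vector $w\in L$ such that
\begin{enumerate}
\item $\pm w$ are the only vectors of $L$ of length $|w|$, and
\item for $p=3,5$, every isometry of $L\otimes\Z_p$ fixing $w$ has determinant $1$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $L=\Z^n$ and $w=(15^{n-1},\dots,15,1)$, and define
\[|x|^2=\sum_{i=1}^n15^{2i}x_i^2+15^{3n}\sum_{i=1}^{n-1}(x_i-15^{n-i}x_n)^2.\]
Then $|w|^2=n15^{2n}<15^{3n}$, while $|x|^2\geq15^{3n}$ for $x\notin\Z w$. This gives (1).

The Gram matrix of $L$ is congruent to $D=\operatorname{diag}(15^{2i})$ modulo $p^{3n}$. So an isometry $\gamma$ of $L\otimes\Z_p$ satisfies ${}^t\gamma D\equiv D\gamma^{-1}\pmod{p^{3n}}$. It follows that $p^{2(l-i)}$ divides $\gamma_{il}$ for $l>i$. Hence $\gamma$ is triangular modulo $p$, and
\[(\gamma w)_i\equiv\gamma_{ii}15^{n-i}\pmod{p^{n-i+1}}.\]
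If $\gamma w=w$, then all $\gamma_{ii}\equiv1\pmod p$. As $\det\gamma=\pm1$, this gives (2).
\end{proof}

\begin{thm}\label{thm:sharp}
For every $n\geq3$ there is a genus of positive definite integral lattices of rank $n$ whose classes have linearly dependent theta series of degree $n-2$.
\end{thm}

\begin{proof}
Take $L$ and $w$ from Lemma \ref{lem:pointed}. Let $G$ be the stabilizer of $w$ in the orthogonal group of $L_\Q$, and let $G_L$ be the stabilizer of $L$ in the adelic group $G_\A$. The character $\chi(\gamma)=\det\gamma_3\det\gamma_5\in\{\pm1\}$ of $G_\A$ is trivial on $G_\Q$. By Lemma \ref{lem:pointed}(2) it is trivial on $G_L$. We claim that
\begin{equation}\label{eq:rel}
\int_{G_\Q\backslash G_\A}\chi(\gamma)\,\theta^{(n-2)}_{\gamma L}\,d\gamma=0.
\end{equation}
The quotient is compact, and the coefficient of the left side at $T$ unfolds to
\[\sum_{X}\int_{G^X_\Q\backslash G_\A}\chi(\gamma)\,\mathbf 1_{(\gamma L)^{n-2}}(X)\,d\gamma.\]
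Here $X$ runs over the $G_\Q$-orbits of tuples in $L_\Q^{n-2}$ with Gram matrix $T$, and $G^X$ is the stabilizer of $X$. The entries of $X$ together with $w$ span a proper subspace, so $G^X_\Q$ contains a reflection. Placing it at the prime $3$ alone shows that $\chi$ is nontrivial on $G^X_\A$. Integrating first over the compact quotient $G^X_\Q\backslash G^X_\A$, we find that each term vanishes. This proves \eqref{eq:rel}.

The left side of \eqref{eq:rel} is a finite sum over $G_\Q\backslash G_\A/G_L$ of theta series from the genus of $L$, each with a nonzero coefficient. It remains to see that the class of $L$ occurs only once. Suppose that a rational isometry $\delta$ maps $\gamma L$ onto $L$. Since $w\in\gamma L$, Lemma \ref{lem:pointed}(1) gives $\delta w=\pm w$. So one of $\pm\delta$ lies in $G_\Q$, and $\gamma\in G_\Q G_L$.
\end{proof}

\section{Further questions}\label{sec:further}

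We have seen that, in bounded level, lattices are told apart in a degree far below the one which linear independence of a genus can require. Several problems remain.

\begin{itemize}
\item We do not know the true order of the least degree which distinguishes even unimodular lattices of rank $n$. Is it $O(n^{1-\delta})$ for some $\delta>0$? Our method cannot pass $n/\log n$, because each vector selected in Lemma \ref{lem:cont} is only guaranteed to lower $d(F)$ by a multiple of $\log n$.
\item Theorem \ref{thm:main} gives a sublinear degree only for $\log m=o(\sqrt{\log n})$. Does degree $o(n)$ determine every lattice of rank $n$? One would have to treat lattices with widely spaced successive minima, on which a Gaussian of a single width sees few directions.
\item Theta series of degree one do not determine quaternary lattices, and by Theorem \ref{thm:sharp} those of degree two can be linearly dependent within a genus. It would be interesting to know whether a quaternary lattice is nevertheless determined by its theta series of degree two.
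\end{itemize}

\end{document}
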